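\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Sharp Liouville and Milnor theorems]{Sharp Liouville and Milnor theorems for complete manifolds with weighted Poincar\'e inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M^n$, $n\geq 3$, be a complete manifold with $\Ric\geq-\gamma\rho$, where $\rho$ is the weight of a Poincar\'e inequality. We prove that if $\gamma<\frac4{n-1}$, then every bounded harmonic function on $M$ is constant and every finitely generated subgroup of $\pi_1(M)$ is virtually nilpotent. Nothing is assumed about the sign or the growth of $\rho$. The constant $\frac4{n-1}$ is optimal for both conclusions. In contrast, for every $n\geq4$ we show that Yau's Liouville theorem for positive harmonic functions fails for some $\gamma<\frac4{n-1}$.
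\end{abstract}
\maketitle

\section{Introduction}

This paper concerns harmonic functions and fundamental groups of complete manifolds whose Ricci curvature is controlled from below by the weight of a Poincar\'e inequality. The structure theory of such manifolds goes back to P. Li and J. Wang \cite{LW}. All manifolds are connected and without boundary.

\begin{defi}
Let $\gamma\geq0$. A complete Riemannian manifold $M^n$ satisfies the condition $(\mathcal R_\gamma)$ if there is a locally Lipschitz function $\rho$, of arbitrary sign, such that
\[
\Ric\geq-\gamma\rho\qquad\text{and}\qquad \int_M\rho\phi^2\leq\int_M|\nabla\phi|^2\quad\text{for all }\phi\in C_c^\infty(M).
\]
\end{defi}

For $\gamma>0$ this condition is also written $\lambda_1(-\gamma\Delta+\Ric)\geq0$, and is called nonnegative Ricci curvature in the spectral sense.

Li and Wang found that the value $\gamma=\frac4{n-1}$ governs the number of ends. Suppose that $n\geq4$, $\gamma=\frac4{n-1}$, $\rho\geq 0$ and the metric $\rho\,ds_M^2$ is complete. They showed that $M$ has one end if $\rho$ tends to zero at infinity \cite{LW}. L. Wang \cite{W} showed that $M$ has one end or is a warped product if $\rho$ tends to a positive limit. For $n=3$ see \cite{LW,MP}. Below this value, no hypothesis on $\rho$ is needed.

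\begin{thm}[Antonelli--Pozzetta--Xu \cite{APX}, Catino--Mari--Mastrolia--Roncoroni \cite{CMMR}]
Let $M^n$ be a noncompact manifold satisfying $(\mathcal R_\gamma)$ with $\gamma<\frac4{n-1}$. Then either $M$ has one end, or it is the product of a line and a compact manifold of nonnegative Ricci curvature.
\end{thm}

The number of ends is a coarse invariant. It does not distinguish $\R^n$ from the hyperbolic space $\mathbb H^n$, which satisfies $(\mathcal R_\gamma)$ exactly when $\gamma\geq\frac4{n-1}$. One is led to ask whether hyperbolic behavior at infinity can occur at all below this constant. When $\Ric\geq0$, two basic theorems exclude it: Yau's Liouville theorem \cite{Y}, and Milnor's theorem \cite{M} that finitely generated subgroups of $\pi_1(M)$ have polynomial growth.

Both theorems extend to $\gamma<\frac1{n-2}$. In that range a conformal change turns $M$ into a complete weighted manifold with the same harmonic functions and with nonnegative Bakry--\'Emery curvature of finite dimension \cite{CMMR}. As far as we know, this is the largest range available in the literature for noncompact manifolds of general dimension. Our first result shows that the Harnack inequality behind this approach does not persist up to $\frac4{n-1}$.

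\begin{prop}\label{prop}
Let $n\geq4$ and $\gamma=\frac{21}{8(n-2)}$, so that $\gamma<\frac4{n-1}$. There is a complete metric on $\R^n$ which satisfies $(\mathcal R_\gamma)$ with a nonnegative weight and carries a nonconstant positive harmonic function.
\end{prop}

Nevertheless, the Liouville theorem for bounded functions and Milnor's theorem hold in the entire range. Put
\begin{equation}\label{const}
\beta=\frac{n-2}{n-1},\qquad \theta=\frac{1+\sqrt{1-\beta\gamma}}2,\qquad
q=\begin{cases}1/\beta,&n\geq4,\\ 1,&n=3,\end{cases}\qquad \eps_0=q(\theta-\beta).
\end{equation}
Since $\theta(1-\theta)=\beta\gamma/4$ and $\beta\geq\frac12$, we have $\eps_0>0$ exactly when $\gamma<\frac4{n-1}$.

\begin{thm}[Main theorem]\label{mthm}
Let $M^n$, $n\geq3$, be a complete manifold satisfying $(\mathcal R_\gamma)$ with $\gamma<\frac4{n-1}$.
\begin{enumerate}
\item Every bounded harmonic function on $M$ is constant. Moreover, if $M$ is nonparabolic with minimal Green's function $G$, then every harmonic function $f$ with $|f|\leq C(1+G(p,\cdot)^{-\eps})$ for some $p\in M$ and $0<\eps<\eps_0$ is constant.
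\item Every finitely generated subgroup of $\pi_1(M)$ is virtually nilpotent, and has polynomial growth of degree at most $2+1/\eps_0$.
\end{enumerate}
For $\gamma=\frac4{n-1}$ and every $n\geq 3$, $M$ can have nonconstant bounded harmonic functions, and $\pi_1(M)$ can be a nonabelian free group.
\end{thm}

For $\gamma=0$ and $n\geq4$ we have $\eps_0=\frac1{n-2}$. Then (1) is the sharp statement on $\R^n$ that harmonic functions of growth order less than one are constant, and the bound in (2) is Milnor's bound $n$.

The theorem applies to stable minimal hypersurfaces. Recall that the bi-Ricci curvature of an orthonormal pair $e,\nu$ is $\Ric(e,e)+\Ric(\nu,\nu)-K(e,\nu)$, where $K$ is the sectional curvature.

\begin{cor}\label{cor}
Let $M^n\to N^{n+1}$ be a complete two-sided stable minimal immersion. Assume that $3\leq n\leq5$ and $N$ has nonnegative sectional curvature, or that $3\leq n\leq4$ and $N$ has nonnegative bi-Ricci curvature. Then bounded harmonic functions on $M$ are constant, and finitely generated subgroups of $\pi_1(M)$ are virtually nilpotent.
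\end{cor}

Let us describe the proof. The harmonic functions that detect nonparabolic ends have finite energy, and this is what allows one to integrate the Bochner formula. A bounded harmonic function need not have finite energy, so we apply the Bochner formula to the Green's function instead. This gives $|\nabla_xG(x,y)|^\beta\leq c_nH(x,y)$, where $H$ is the Green's function of $-\Delta-\beta\gamma\rho$. Estimates of this kind are due to Colding \cite{C} for $\Ric\geq0$, and to Cabr\'e, Catino, Mari, Mastrolia and Roncoroni \cite{CCMMR} under spectral bounds.

The main point is to use this estimate with $x$ fixed and \emph{the pole $y$ going to infinity}. A version of the decay estimate of \cite{LW} shows that, on average, $H$ decays at least as fast as any power of $G$ below $\theta$. When $\theta>\beta$, it follows that $\nabla_x\log G(x,y)$ tends to zero on average, at a definite rate. The decay gives (1). The rate gives a polynomial lower bound for $G$ along orbits of the deck group, which replaces volume comparison in the proof of (2).

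Section 2 collects known facts on Green's functions and groups. The Main Theorem and Corollary \ref{cor} are proved in Section 3, and Proposition \ref{prop} in Section 4.

\section{Preliminary}

We write $\|\cdot\|$ for the $L^2$ norm. The letters $C,c$ denote positive constants that may change from line to line, unless they are given another meaning.

\subsection{About the Green's function}
Let $M$ be nonparabolic, and let $\Omega_j$ be an exhaustion by smooth bounded domains. Let $G^j$ be the Dirichlet Green's function of $\Omega_j$, extended by zero. Then $G^j$ increases to the minimal Green's function $G$, which is symmetric and invariant under isometries. We write $G_p=G(p,\cdot)$, so that $-\Delta G_p=\delta_p$. The function $G_p$ is bounded outside any neighborhood of $p$. It need not tend to zero at infinity, so we record the following standard facts.

\begin{lemma}\label{green}
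Let $\chi$ be smooth on $[0,\infty)$ and constant for large arguments.
\begin{enumerate}
\item $\|\nabla(G_p-G_p^j)\|\to0$ and $\|\nabla\chi(G_p)-\nabla\chi(G^j_p)\|\to0$ as $j\to\infty$.
\item $\|\nabla\chi(G_p)\|^2=\|\nabla\chi(G^j_p)\|^2=\int_0^\infty(\chi')^2$.
\item $\int|\nabla\log G_p|^2\phi^2\leq4\int|\nabla\phi|^2$ for Lipschitz $\phi$ with compact support in $M\setminus\{p\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i>j$, the function $u=G^i_p-G^j_p$ is harmonic in $\Omega_j$ and vanishes on $\partial\Omega_i$. Hence $\int\langle\nabla G^j_p,\nabla u\rangle=0$ and $\|\nabla u\|^2=\int\langle\nabla G_p^i,\nabla u\rangle=u(p)$. This tends to zero as $i,j\to\infty$, which proves the first part of (1). In particular $\nabla G_p\in L^2$ away from $p$, and the second part follows by dominated convergence. The flux of $G_p^j$ through each regular level set is $1$, so (2) follows from the co-area formula and (1). Finally, (3) follows from $\Delta G_p^{1/2}=-\frac14|\nabla\log G_p|^2G_p^{1/2}$, as in \cite{LW}.
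\end{proof}

\subsection{About the Schr\"odinger operator}\label{schr}
The Poincar\'e inequality with weight $\rho$ holds if and only if there is a positive function $u$ with $\Delta u+\rho u\leq0$, see \cite{FS}. Hence $(\mathcal R_\gamma)$ passes to Riemannian coverings.

Suppose that $M$ is nonparabolic and satisfies $(\mathcal R_\gamma)$ with $\beta\gamma<1$. The quadratic form of $\mathcal L=-\Delta-\beta\gamma\rho$ satisfies
\begin{equation}\label{Q}
Q(\phi)=\int|\nabla\phi|^2-\beta\gamma\rho\phi^2\geq(1-\beta\gamma)\|\nabla\phi\|^2.
\end{equation}
Thus $\mathcal L$ is subcritical, and its Dirichlet Green's functions $H^j$ on $\Omega_j$ increase to a positive symmetric Green's function $H$; see \cite[Section 2]{CMMR}. We have $H_p/G_p\to1$ at $p$. If $\zeta$ vanishes near $p$ and equals $1$ outside a small ball, then $Q(\zeta H_p^j)=\int(H^j_p)^2|\nabla\zeta|^2\leq C$. By \eqref{Q}, $\nabla H_p\in L^2$ outside any neighborhood of $p$.

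\subsection{About growth of groups}
Let $\Gamma$ be a group with a finite symmetric generating set $S$. Let $|g|$ be the word length, and let $V(R)=\#\{g:|g|\leq R\}$.

\begin{thm}\label{groups}
\begin{enumerate}
\item {\rm(Varopoulos, see \cite{VSC}.)} If $d>2$ and $V(R)\geq cR^d$ for all $R\geq1$, then every finitely supported function $u$ on $\Gamma$ satisfies
\[
\Big(\sum_g|u(g)|^{\frac{2d}{d-2}}\Big)^{\frac{d-2}d}\leq C\sum_{g\in\Gamma,\,s\in S}|u(g)-u(gs)|^2.
\]
\item {\rm(Gromov \cite{G}, van den Dries--Wilkie \cite{DW}.)} If $\liminf_{R\to\infty}R^{-d}V(R)<\infty$ for some $d$, then $\Gamma$ is virtually nilpotent.
\item {\rm(Bass \cite{B}, Guivarc'h.)} If $\Gamma$ is virtually nilpotent, then $cR^d\leq V(R)\leq CR^d$ for some integer $d$ and all $R\geq 1$.
\end{enumerate}
\end{thm}

\section{Proof of Main Theorem}

We first prove three lemmas, in which $M$ is nonparabolic and satisfies $(\mathcal R_\gamma)$.

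For $\rho\geq0$ and $n\geq4$, the first lemma is essentially contained in \cite[Theorem 1.2]{CCMMR}. That theorem also gives a closely related bound for $n=3$ and $\gamma<\frac32$. We need weights of either sign and the full range in dimension three, so we include a proof. It approximates $G$ by functions with integrable gradient.

\begin{lemma}[Gradient estimate]\label{grad}
If $\beta\gamma<1$, then for every $y\in M$,
\[
|\nabla G_y|^\beta\leq c_nH_y\quad\text{on }M\setminus\{y\},\qquad c_n=(n-2)|S^{n-1}|^{\frac1{n-1}}.
\]
\end{lemma}

\begin{proof}
Fix $c'>c_n$. By the asymptotics at the pole, $|\nabla G_y|^\beta/H_y\to c_n$ at $y$. Choose a small ball $B$ about $y$ with $|\nabla G_y|^\beta<c'H_y$ on $\overline B\setminus\{y\}$. For $0<\kappa<1$, solve
\[
\Delta f=\kappa|\nabla f|\ \text{ in }\Omega_j\setminus\overline B,\qquad f=G_y\ \text{ on }\partial B,\qquad f=0\ \text{ on }\partial\Omega_j.
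\]
The equation has the form $\Delta f=\langle X,\nabla f\rangle$ with $|X|\leq1$. So the maximum principle and the $W^{2,p}$ estimates give a priori bounds, and a solution exists by the Leray--Schauder theorem \cite[Chapters 9 and 11]{GT}. It is subharmonic, and $0\leq f\leq G_y$. It satisfies $C^{1,\alpha}$ bounds on compact subsets of $M\setminus B$ that are independent of $\kappa$ and of large $j$.

The outer normal derivative of $f$ on $\partial\Omega_j$ is nonpositive. Integrating $\Delta f$ and $f\Delta f$, we therefore get
\begin{equation}\label{L1}
\kappa\int|\nabla f|\leq C,\qquad\int|\nabla f|^2\leq C,
\end{equation}
with $C$ independent of $j$ and $\kappa$. Letting $j\to\infty$ along a subsequence gives a solution $f_\kappa$ on $M\setminus B$ with the same bounds. Any subsequential limit of $f_\kappa$ as $\kappa\to0$ is harmonic, lies between $0$ and $G_y$, and equals $G_y$ on $\partial B$. By the maximum principle it dominates every $G^j_y$, so it is $G_y$. Thus $f_\kappa\to G_y$ in $C^1$ on compact subsets of $M\setminus B$.

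Let $z=|\nabla f_\kappa|$. On the open set $\{z>0\}$ the function $f_\kappa$ is smooth. There put $z_\nu=\langle\nabla z,\nabla f_\kappa\rangle/z$. Splitting the Hessian along $\nabla f_\kappa$ and its orthogonal complement gives
\[
|\nabla^2f_\kappa|^2\geq z_\nu^2+2(|\nabla z|^2-z_\nu^2)+\frac{(\kappa z-z_\nu)^2}{n-1}\geq\frac n{n-1}|\nabla z|^2-\frac{2\kappa zz_\nu}{n-1}.
\]
Since $\langle\nabla\Delta f_\kappa,\nabla f_\kappa\rangle=\kappa zz_\nu$, the Bochner formula yields
\[
z\Delta z\geq\frac{|\nabla z|^2}{n-1}-\kappa z|\nabla z|-\gamma\rho z^2.
\]
Equivalently, $\Phi=z^\beta$ satisfies $\mathcal L\Phi\leq\kappa|\nabla\Phi|$ on $\{z>0\}$.

Let $w=(\Phi-c'H_y)_+$. This function is locally Lipschitz and supported in $\{z>0\}$. For small $\kappa$ it vanishes near $\partial B$, and we extend it by zero to $B$. As $1\leq2\beta\leq2$, \eqref{L1} gives $\|w\|^2\leq\int(z+z^2)\leq C/\kappa$. Let $0\leq\phi\leq1$ be a compactly supported cut-off function. Testing $\mathcal L(\Phi-c'H_y)\leq\kappa|\nabla\Phi|$ with $\phi^2w$ and using \eqref{Q}, we obtain
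\begin{align*}
(1-\beta\gamma)\|\nabla(\phi w)\|^2&\leq\|w\nabla\phi\|^2+\kappa\int\phi^2w|\nabla\Phi|\\
&\leq\|w\nabla\phi\|^2+\kappa\|w\|\left(\|\nabla(\phi w)\|+\|w\nabla\phi\|+c'\|\nabla H_y\|_{L^2(M\setminus B)}\right).
\end{align*}
By completeness we can let $\phi\to1$ with $\sup|\nabla\phi|\to0$. Since $\kappa\|w\|\leq C\sqrt\kappa$, this gives $\|\nabla w\|^2\leq C\sqrt\kappa$. Letting $\kappa\to0$, we see that $(|\nabla G_y|^\beta-c'H_y)_+$ is constant. It vanishes near $\partial B$, so it is zero. Finally let $c'\to c_n$.
\end{proof}

From now on $\gamma<\frac4{n-1}$, so that $\beta\gamma<1$, and we fix $0<\eps<\eps_0$. The next lemma is an $L^{2q}$ variant of the decay estimate in \cite{LW}, for the weight in Lemma \ref{green}(3).

\begin{lemma}[Decay estimate]\label{decay}
For every ball $B$ centered at $p$,
\[
\int_{M\setminus B}\bigg(\frac{H_p}{G_p^\beta}\bigg)^{2q}G_p^{-1-2\eps}|\nabla G_p|^2<\infty.
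\]
\end{lemma}

\begin{proof}
Put $A=(2q-1)/q^2$. We have $A>\beta\gamma$. This is clear for $n=3$, where $A=1$. For $n\geq4$ it holds because $A=\beta\frac n{n-1}$ and $\gamma<\frac4{n-1}$.

The function $u=(H^j_p)^q$ is $C^1$ on $\overline\Omega_j\setminus\{p\}$, vanishes on $\partial\Omega_j$, and satisfies
\[
u\Delta u=(1-q^{-1})|\nabla u|^2-q\beta\gamma\rho u^2.
\]
Let $\phi$ be smooth and zero near $p$. Multiplying by $\phi^2/q$ and integrating by parts gives
\[
A\int\phi^2|\nabla u|^2-\frac1{2q}\int u^2\Delta\phi^2=\beta\gamma\int\rho(\phi u)^2\leq\beta\gamma\|\nabla(\phi u)\|^2.
\]
Since $\int\phi^2|\nabla u|^2=\|\nabla(\phi u)\|^2+\int u^2\phi\Delta\phi$, this becomes
\begin{equation}\label{agmon}
(A-\beta\gamma)\|\nabla(\phi u)\|^2+\int u^2\Big(\frac{q-1}{q^2}\phi\Delta\phi-\frac1q|\nabla\phi|^2\Big)\leq0.
\end{equation}

Let $\sigma=\beta+\eps/q$ and $\ell=q\sigma-\frac12$. Take $\phi=\zeta G_p^{-\ell}$, where $\zeta$ is smooth, vanishes near $p$ and equals $1$ outside $B$. Outside $B$ we have
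\[
\phi\Delta\phi=\ell(\ell+1)\phi^2|\nabla\log G_p|^2,\qquad|\nabla\phi|^2=\ell^2\phi^2|\nabla\log G_p|^2.
\]
Apply Lemma \ref{green}(3) to the first term of \eqref{agmon}. The part of the second term over $B$ is bounded independently of $j$, so
\[
\Big(\frac{A-\beta\gamma}4+\frac{\ell(q-1-\ell)}{q^2}\Big)\int_{\Omega_j\setminus B}u^2G_p^{-2\ell-2}|\nabla G_p|^2\leq C.
\]
The coefficient equals $\sigma(1-\sigma)-\beta\gamma/4$, which is positive because $\frac12<\sigma<\theta$. Also $2\ell+2=2q\beta+1+2\eps$. The lemma follows by letting $j\to\infty$.
\end{proof}

We now combine the two estimates by means of the symmetry of $G$ and $H$.

\begin{lemma}[Change of pole]\label{pole}
Let $p,x\in M$ and $D=G_x-G_p$. Then $C^{-1}G_p\leq G_x\leq CG_p$ outside a compact set, and
\[
\int_{\{G_p<t\}}\left(|\nabla D|^2+D^2|\nabla\log G_p|^2\right)=o(t^{1+2\eps})\qquad\text{as }t\to0.
\]
\end{lemma}

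\begin{proof}
Join $p$ to $x$ by a smooth curve, and let $K$ be a compact connected neighborhood of the curve. For $y\notin K$, the functions $G_y$ and $H_y$ are positive solutions of fixed elliptic equations on $K$. By the local Harnack inequality, their values along the curve are comparable to $G_y(p)=G_p(y)$ and $H_y(p)=H_p(y)$, with constants independent of $y$. This proves the first assertion. Integrating Lemma \ref{grad} along the curve gives
\[
|D(y)|=|G_y(x)-G_y(p)|\leq CH_p(y)^{1/\beta}.
\]
Since $q\leq1/\beta$, it follows that
\[
\frac{|D|}{G_p}\leq C\min\Big\{1,\big(H_p/G_p^\beta\big)^{1/\beta}\Big\}\leq C\big(H_p/G_p^\beta\big)^q\qquad\text{outside }K.
\]
For small $t$ the set $\{G_p\leq2t\}$ is disjoint from $K$. By Lemma \ref{decay},
\begin{equation}\label{D2}
\int_{\{G_p<t\}}D^2|\nabla\log G_p|^2\leq Ct^{1+2\eps}\int_{\{G_p<t\}}\big(H_p/G_p^\beta\big)^{2q}G_p^{-1-2\eps}|\nabla G_p|^2=o(t^{1+2\eps}).
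\end{equation}

Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$, and put $\phi=1-\chi(G_p/t)$. The function $D$ is harmonic near the support of $\phi$, so
\[
\int\big\langle\nabla D,\nabla\big(\phi^2(G^j_x-G_p^j)\big)\big\rangle=0.
\]
On this support $G_x^j-G_p^j\to D$ boundedly, and the gradients converge in $L^2$. Also $\nabla\phi\in L^2$. In the limit we get $\|\phi\nabla D\|^2=-2\int\phi D\langle\nabla D,\nabla\phi\rangle$, whence
\[
\int_{\{G_p<t\}}|\nabla D|^2\leq4\|D\nabla\phi\|^2\leq C\int_{\{G_p<2t\}}D^2|\nabla\log G_p|^2.
\]
Now \eqref{D2} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm}(1)]
On a compact or parabolic manifold, bounded harmonic functions are constant. So let $M$ be nonparabolic, and let $f$ be harmonic with $|f|\leq C(1+G_p^{-\eps})$. Fix $x\in M$, let $t$ be small, and keep the notation $D,\chi$ from above.

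The function $\chi(2G_p^j/t)$ has compact support, on which $|f|\leq Ct^{-\eps}$. The Caccioppoli inequality with this cut-off and Lemma \ref{green}(2) give, as $j\to\infty$,
\begin{equation}\label{fenergy}
\int_{\{G_p\geq t\}}|\nabla f|^2\leq Ct^{-1-2\eps}.
\end{equation}
Put $\phi_j=\chi(G_p^j/t)$. For large $j$ it equals $1$ on a fixed neighborhood of $\{p,x\}$. We have
\[
f(x)-f(p)=\int\langle\nabla D,\nabla(\phi_jf)\rangle,\qquad0=\int\langle\nabla f,\nabla(\phi_jD)\rangle,
\]
and therefore
\[
f(x)-f(p)=\int\langle f\nabla D-D\nabla f,\nabla\phi_j\rangle.
\]
The field $f\nabla D-D\nabla f$ is in $L^2$ on $\{G_p\geq t\}$ away from $p$ and $x$. By Lemma \ref{green}(1) we may replace $\phi_j$ by $\phi=\chi(G_p/t)$. Now $\nabla\phi$ vanishes outside $\{t<G_p<2t\}$, and it satisfies $|\nabla\phi|\leq C|\nabla\log G_p|$ and $\|\nabla\phi\|\leq Ct^{-1/2}$. By Lemma \ref{pole} and \eqref{fenergy},
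\[
|f(x)-f(p)|\leq Ct^{-\eps}\cdot o(t^{\frac12+\eps})\cdot t^{-\frac12}+Ct^{-\frac12-\eps}\cdot o(t^{\frac12+\eps}).
\]
Letting $t\to0$ gives $f(x)=f(p)$.
\end{proof}

For part (2) we replace $M$ by its universal cover, which satisfies $(\mathcal R_\gamma)$ by Section \ref{schr}. Let $\Gamma$ be a group of deck transformations with a finite symmetric generating set $S$, and fix $p\in M$.

\begin{lemma}[Green's function along an orbit]\label{orbit}
If $M$ is nonparabolic, then $G(p,gp)\geq c|g|^{-1/\eps}$ for all $g\in\Gamma\setminus\{1\}$.
\end{lemma}

\begin{proof}
Fix a smooth concave function $F$ on $[0,\infty)$ which is the identity on $[0,1]$ and is constant on $[2,\infty)$. For small $t$ put $\Psi_x=F(G_x/t)$. This function is smooth and superharmonic, and $0<\Psi_x\leq G_x/t$. By Lemma \ref{green}(2),
\begin{equation}\label{norm}
t^{-1}\leq\|\nabla\Psi_x\|^2\leq2t^{-1}.
\end{equation}
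Let $x=sp$ with $s\in S$. Then
\[
t\nabla(\Psi_x-\Psi_p)=F'(G_x/t)\nabla D+\big(F'(G_x/t)-F'(G_p/t)\big)\nabla G_p.
\]
By the first assertion of Lemma \ref{pole}, the right side vanishes outside $\{G_p<Ct\}$. On this set its norm is at most $|\nabla D|+C|D||\nabla\log G_p|$. Hence Lemma \ref{pole} gives $\|\nabla(\Psi_{sp}-\Psi_p)\|\leq Ct^{\eps-1/2}$. Since $\Gamma$ acts by isometries, the triangle inequality yields
\[
\|\nabla(\Psi_{gp}-\Psi_p)\|\leq C|g|t^{\eps-\frac12}\qquad\text{for all }g\in\Gamma.
\]
Together with \eqref{norm}, this shows that
\begin{equation}\label{lower}
\int\langle\nabla\Psi_{gp},\nabla\Psi_p\rangle\geq\frac1{2t}\qquad\text{whenever }|g|t^\eps\leq c.
\end{equation}
On the other hand, for any $x\neq p$ and large $j$,
\[
\int\langle\nabla F(G^j_x/t),\nabla\Psi_p\rangle=\int F(G_x^j/t)(-\Delta\Psi_p)\leq\frac1t\int G^j_x(-\Delta\Psi_p)\leq\frac{\Psi_p(x)}t\leq\frac{G(p,x)}{t^2}.
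\]
Take $x=gp$, let $j\to\infty$ and compare with \eqref{lower}. We get $G(p,gp)\geq t/2$ for all small $t$ with $|g|t^\eps\leq c$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm}(2)]
We may assume that $\Gamma$ is infinite. Choose $r_0>0$ so that the translates of $B(p,2r_0)$ are disjoint, and put $B=B(p,r_0)$. We claim that for each large $R$ there is a compactly supported Lipschitz function $\phi$ with
\begin{equation}\label{cap}
\phi\geq1\ \text{ on }\bigcup_{|g|\leq R}gB,\qquad\|\nabla\phi\|^2\leq CR^{1/\eps}.
\end{equation}
If $M$ is parabolic, this holds because compact sets have zero capacity. Otherwise, apply Lemma \ref{orbit} and the Harnack inequality on the mutually isometric balls $gB(p,2r_0)$. They give $G_p\geq2t$ on the closure of the union in \eqref{cap}, with $t=cR^{-1/\eps}$. Then $\phi=F(G^j_p/t)$ satisfies \eqref{cap} for large $j$.

Let $u(g)$ be the mean value of $\phi$ on $gB$. The function $u$ has finite support. Choose a smooth bounded connected domain $\Omega$ containing $B$ and all $sB$, $s\in S$. The Neumann--Poincar\'e inequality on $\Omega$ gives $|u(g)-u(gs)|^2\leq C\int_{g\Omega}|\nabla\phi|^2$. The translates $g\Omega$ have bounded overlap, so
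\[
\sum_{g,s}|u(g)-u(gs)|^2\leq CR^{1/\eps}.
\]

Suppose that $d>2$ and $V(R)\geq cR^d$ for all $R\geq1$. By Theorem \ref{groups}(1),
\[
cR^{d-2}\leq V(R)^{\frac{d-2}d}\leq CR^{1/\eps}
\]
for large $R$. As $\eps<\eps_0$ is arbitrary, $d\leq2+1/\eps_0$. Consequently $\liminf R^{-d}V(R)=0$ for every $d>2+1/\eps_0$, and $\Gamma$ is virtually nilpotent by Theorem \ref{groups}(2). By Theorem \ref{groups}(3), its degree of growth is at most $2+1/\eps_0$.
\end{proof}

\begin{proof}[Sharpness]
The space $\mathbb H^n$ satisfies $(\mathcal R_\gamma)$ with $\gamma=\frac4{n-1}$ and $\rho=\frac{(n-1)^2}4$, and it has nonconstant bounded harmonic functions. Let $\Gamma$ be a Schottky group of rank two whose generators have large translation lengths, so that its critical exponent is at most $\frac{n-1}2$. The bottom of the spectrum of $\mathbb H^n/\Gamma$ is then $\frac{(n-1)^2}4$, see \cite{S}. So this quotient satisfies the same condition, and its fundamental group is free of rank two.
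\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\nu$ be the unit normal and $\mathrm{II}$ the second fundamental form. Stability is the Poincar\'e inequality with weight $\rho=|\mathrm{II}|^2+\Ric_N(\nu,\nu)$. For a unit tangent vector $e$, the Gauss equation gives
\[
\Ric_M(e,e)=\Ric_N(e,e)-K_N(e,\nu)-|\mathrm{II}(e,\cdot)|^2,\qquad|\mathrm{II}(e,\cdot)|^2\leq\tfrac{n-1}n|\mathrm{II}|^2.
\]
Thus $(\mathcal R_\gamma)$ holds with $\gamma=\frac{n-1}n$ in the first case and with $\gamma=1$ in the second. In the stated dimensions these numbers are less than $\frac4{n-1}$.
\end{proof}

\section{Warped product: proof of Proposition \ref{prop}}

Put $k=n-2\geq2$, so that $\gamma=\frac{21}{8k}$. On $\R^n=\R^{k+1}\times\R$ let $r$ be the radial coordinate of the first factor, $t$ the coordinate of the second, and $\tau=\log r$. We use a metric
\[
ds^2_M=dr^2+\eta^2dt^2+\psi^2ds^2_{S^k},
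\]
where $\log\eta$ and $\log\psi$ are smoothings of piecewise linear functions of $(t,\tau)$. On a thin wedge in the $(t,\tau)$-plane the operator $r^2\Delta$ will have constant coefficients. We will correct an exponential solution on this wedge to a global positive harmonic function.

\subsection{The metric}
Put $\lambda=\frac{\sqrt{53}}8k$ and $\mu=0.87k$. Then $\mu<\frac78k$ and $\frac32\lambda<\mu+\frac k2$. Fix $\alpha>0$ so small that, with $\delta=\tan2\alpha$,
\begin{equation}\label{alpha}
\delta<\tfrac12,\qquad\lambda\sin2\alpha<\tfrac14,\qquad\tfrac32(\lambda+\mu\delta)+\lambda\sin2\alpha<\mu+\tfrac k2.
\end{equation}
Let $L$ be a large parameter and $\vartheta=L^{-1/2}$. In this section $o(1)$ denotes a quantity that tends to zero as $L\to\infty$, uniformly on the region considered.

Fix a smooth convex $h_1$ with $h_1(x)=0$ for $x\leq-1$ and $h_1(x)=x$ for $x\geq1$. Put $h(x)=Lh_1(x/L)$, so that $h(x)\geq\max\{x,0\}$, $0\leq h'\leq1$ and $h''=O(1/L)$. Define functions of $t$ by
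\[
T=L^2+\tfrac23h(t),\qquad T_1=4L+\delta h(t),\qquad T_2=\frac{T+\vartheta T_1}{1+\vartheta}.
\]
For large $L$ we have $T_2-T_1\geq L^2/2$. Set
\begin{align*}
\log\eta&=h(\tau)+\vartheta h(\tau-T_1)-(1+\vartheta)h(\tau-T_2),\\
\log(\psi/r)&=\tfrac34\log\eta-\tfrac14\big(h(\tau+3T+7L)-h(\tau+3L)\big).
\end{align*}
Near the axis $r=0$ we have $\eta=1$ and $\psi=r$, so the metric is smooth. As $\tau$ increases, $\log\eta$ increases from $0$ to $T$. Thus $\eta\geq1$ and the metric is complete. Everywhere $\psi\leq r$, and
\begin{equation}\label{psi}
\log(\psi/r)=\tfrac34(\log\eta-T)-L\leq-L\qquad\text{for }\tau\geq-2L.
\end{equation}

Introduce
\[
v=r/\eta,\quad Y=v\partial_t,\quad a=\partial_\tau\log\eta,\quad b=\partial_\tau\log\psi,\quad c=-Y\log\psi,\quad m=kb+a-1.
\]
For $\tau\leq-2L$ we have $a=0$ and $\frac34\leq b\leq1$. For $\tau\geq-2L$ we have $0\leq a\leq1+\vartheta$ and $b=1+\frac34a$. In particular $m\geq\frac12$. For $\tau\geq T_2+L$ we have $(a,b,c)=(0,1,0)$.

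Consider the region $\tau\leq T_2+L$. There $v\leq1$. Moreover $v\leq e^{-\sqrt L}$ when $\tau\leq-L$ or $\tau\geq T_1+L$. For $|\tau|\leq L$ we have $-\log v=L\int_{\tau/L}^1(1-h_1')$ and $a=h_1'(\tau/L)$. For $L\leq\tau\leq T_2-L$ we have $|a-1|\leq\vartheta$. Also $|\partial_t\log\eta|\leq\vartheta$ for $\tau\leq T_2-L$. These facts and \eqref{psi} give
\begin{equation}\label{dich}
\min\{v,|a-1|\}=o(1),\quad Y\log\eta=o(1),\quad c=\tfrac12vh'(t)+o(1)\qquad\text{for }\tau\leq T_2+L.
\end{equation}

The first derivatives of $\log\eta$ and $\log\psi$ in $(t,\tau)$ are bounded independently of $L$, and their second derivatives are $O(1/L)$. Since $Y^2=v^2\partial_t^2-(Y\log\eta)Y$, the functions $\partial_\tau a$, $\partial_\tau b$, $Yb$ and $Yc$ are $o(1)$ everywhere. Finally, $(a,b,c)$ is everywhere within $o(1)$ of the union of the three segments
\begin{gather*}
\Lambda_1=\{(0,b,0):\tfrac34\leq b\leq1\},\qquad\Lambda_2=\{(a,1+\tfrac34a,0):0\leq a\leq1\},\\
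\Lambda_3=\{(1,\tfrac74,c):0\leq c\leq\tfrac12\}.
\end{gather*}

\subsection{The curvature}
\begin{lemma}
For large $L$ the metric satisfies $(\mathcal R_\gamma)$ with a nonnegative weight.
\end{lemma}

\begin{proof}
Let $e_1=\partial_r$, $e_2=\eta^{-1}\partial_t$ and $X=(me_1-kce_2)/(2r)$. Expanding $\int|\nabla\phi+\phi X|^2\geq0$ gives $\int\rho_0\phi^2\leq\int|\nabla\phi|^2$ for $\phi\in C_c^\infty(\{r>0\})$, where
\[
\rho_0=\operatorname{div}X-|X|^2,\qquad r^2\rho_0=\tfrac14(m^2+k^2c^2)+o(1)\geq\tfrac1{16}-o(1).
\]
It is enough to show that $\Ric\geq-\gamma\rho_0$ for $r>0$. Indeed, we then define $\gamma\rho$ to be the negative part of the lowest Ricci eigenvalue. This $\rho$ is locally Lipschitz and $0\leq\rho\leq\rho_0$. The Poincar\'e inequality with weight $\rho$ extends to all test functions, because the axis has codimension at least three.

The metric is a warped product over the surface $\Sigma$ with metric $dr^2+\eta^2dt^2$, and the Ricci tensor has no mixed terms. On the sphere directions its eigenvalue is
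\[
(k-1)\frac{1-|\nabla\psi|^2}{\psi^2}-\frac{\Delta_\Sigma\psi}\psi=\frac{(k-1)(r^2/\psi^2-b^2-c^2)-(b^2-b+ab+c^2)+o(1)}{r^2}.
\]
For $\tau\geq-2L$ this is positive by \eqref{psi}. For $\tau\leq-2L$ it is at least $-o(1)/r^2$, because $r/\psi\geq1\geq b$, $a=0$ and $c=o(1)$.

On $T\Sigma$ we have $-\Ric=(\eta_{rr}/\eta)I+k\psi^{-1}\nabla_\Sigma^2\psi$. In the frame $e_1,e_2$ this reads $-r^2\Ric=N+o(1)$, where
\[
N=(a^2-a)I+k\begin{pmatrix}b^2-b&-c(b-a)\\-c(b-a)&ab+c^2\end{pmatrix}.
\]
By compactness, it remains to check that on each $\Lambda_i$ the largest eigenvalue of $N$ is strictly less than $\frac{21}{32k}(m^2+k^2c^2)$.

On $\Lambda_1$ we have $N\leq0$.

On $\Lambda_2$ the largest eigenvalue is $am$, since $b-1\leq a$. As $k\geq2$, we have $m/k\geq\frac12+\frac54a$. The claim follows from $\frac{21}{32}(\frac12+\frac54a)>a$ for $0\leq a\leq1$.

On $\Lambda_3$ put $s=\frac{49}{16}+c^2\leq\frac{53}{16}$, so that $m^2+k^2c^2=k^2s$. The matrix $N/k$ has trace $s$ and determinant $\frac34s$. So the largest eigenvalue of $N$ is
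\[
\frac{ks}2\Big(1+\sqrt{1-3/s}\Big)\leq\frac{ks}2\Big(1+\sqrt{5/53}\Big)<\frac{ks}2\Big(1+\frac5{16}\Big)=\frac{21}{32}ks.\qedhere
\]
\end{proof}

\subsection{The harmonic function}
On functions of $(t,\tau)$,
\[
r^2\Delta=\partial_\tau^2+m\partial_\tau+Y^2-kcY.
\]
Let $U=(v/\psi^k)^{1/2}$. Then $\partial_\tau\log U=-m/2$, and $Y\log U=kc/2+o(1)$ for $\tau\leq T_2$. Suppose that $w(t,\tau)$ has first derivatives bounded independently of $L$ and second derivatives $O(1/L)$. Then
\begin{equation}\label{Uw}
\frac{r^2\Delta(Ue^w)}{Ue^w}=(\partial_\tau w)^2+(Yw)^2-\frac{m^2+k^2c^2}4+o(1)\qquad\text{for }\tau\leq T_2.
\end{equation}
On the wedge
\[
\mathcal W=\{t>L,\ L<\tau<3L+\delta t\}
\]
we have exactly $v=1$ and $(a,b,c)=(1,\frac74,\frac12)$, so $(m^2+k^2c^2)/4=\lambda^2$. There \eqref{Uw} has no error term when $w$ is linear. Hence
\[
E=U\exp\big(\lambda(t\cos\alpha+\tau\sin\alpha)\big)
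\]
is harmonic on $\mathcal W$.

For $i=0,1$ let $(\xi_i,\zeta_i)=\lambda\cos\alpha\cdot(\cos2i\alpha,\sin2i\alpha)$, and put
\[
W_i=Ue^{w_i},\qquad w_i=\xi_ih(t)+\zeta_i\tau-\mu h(\tau-T_1-2L).
\]

\begin{lemma}\label{super}
For large $L$ there are $c_0>0$, $0<\eps_1<\frac12$ and $C$ such that
\[
r^2\Delta W_i\leq-c_0W_i\ \text{ for }\tau\leq T_2-L,\qquad W_i\leq Cr^{-\eps_1}\ \text{ for }T_2-2L\leq\tau\leq T_2-L.
\]
\end{lemma}

\begin{proof}
We evaluate \eqref{Uw} up to $o(1)$. First let $\tau\leq T_1+L$. Then $\partial_\tau w_i=\zeta_i<\frac14$ and $Yw_i=\xi_iy$, where $y=vh'(t)\in[0,1]$. By \eqref{dich} there are two cases. If $v=o(1)$, the right side of \eqref{Uw} is at most $\zeta_i^2-\frac1{16}<0$. If $a=1+o(1)$, it equals
\[
\zeta_i^2+\xi_i^2y^2-\tfrac{49}{64}k^2-\tfrac1{16}k^2y^2.
\]
This expression is affine in $y^2$, is negative at $y=0$, and equals $-\lambda^2\sin^2\alpha$ at $y=1$.

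Next let $T_1+L\leq\tau\leq T_2-L$. Then $v=o(1)$, $m=\frac74k+o(1)$ and $|\partial_\tau w_i|\leq\mu$. So the right side is at most $\mu^2-(\frac78k)^2<0$. This proves the first inequality.

On the strip $T_2-2L\leq\tau\leq T_2-L$ we have $U\leq Cr^{-k/2}$ by \eqref{psi}, with $C$ depending on $L$. There $\tau>0$, and $h(t)=(\frac32+o(1))\tau$ up to an error bounded in terms of $L$. Thus
\[
\log W_i\leq\Big(\tfrac32(\xi_i+\mu\delta)+\zeta_i-\mu-\tfrac k2+o(1)\Big)\tau+C.
\]
The coefficient of $\tau$ is negative by \eqref{alpha}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Fix $L$ so that both lemmas hold. Let $\chi_1$ be a cut-off function of $\tau-T_2$ which equals $1$ for $\tau\leq T_2-2L$ and $0$ for $\tau\geq T_2-L$. Since $m\geq\frac12$, we have $r^2\Delta r^{-\eps_1}\leq-\eps_1(\frac12-\eps_1)r^{-\eps_1}$ for all $r>0$. By Lemma \ref{super}, the terms of $r^2\Delta(\chi_1W_i)$ that contain derivatives of $\chi_1$ are $O(r^{-\eps_1})$. So for a large constant $C_1$, the function
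\[
Z=\chi_1(W_0+W_1)+C_1r^{-\eps_1}
\]
satisfies $r^2\Delta Z\leq-c_0\chi_1(W_0+W_1)$ for $r>0$. It tends to $+\infty$ at the axis.

Let $\chi_2\geq0$ be a cut-off function supported in $\mathcal W$, with bounded derivatives in $(t,\tau)$, which equals $1$ at $(t,\tau)$-distance at least $1$ from $\partial\mathcal W$. The two unbounded edges of $\mathcal W$ have directions $(\cos2i\alpha,\sin2i\alpha)$, $i=0,1$. On $\mathcal W$ the function $\log(E/W_i)$ is linear, and it is constant in the $i$-th of these directions. Hence $E\leq C(W_0+W_1)$ on the support of $\nabla\chi_2$. Since $\chi_1=1$ on $\mathcal W$, there is a constant $C_2$ with
\[
|\Delta(\chi_2E)|\leq-C_2\Delta Z\qquad\text{for }r>0.
\]

Let $\Omega_j$ be an exhaustion of $\R^n$, and let $f_j$ be harmonic on $\Omega_j$ with boundary values $\chi_2E$. By the maximum principle, $f_j\geq0$ and $|f_j-\chi_2E|\leq C_2Z$. By the local Harnack inequality, a subsequence converges to a harmonic function $f\geq0$ on $\R^n$ with $|f-\chi_2E|\leq C_2Z$.

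The ray $\tau=t\tan\alpha$ eventually lies in $\{\chi_2=1\}$. Along it $W_i/E\to0$, because $|(\xi_i,\zeta_i)|<\lambda$. Also $E\to\infty$, because $U$ is a constant multiple of $e^{kt/4-7k\tau/8}$ on $\mathcal W$ and $\lambda>\frac78k$. Hence $Z/E\to0$ and $f\to\infty$ along this ray. So $f$ is nonconstant, and it is positive by the strong maximum principle.
\end{proof}

\end{document}
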